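\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\B}{\mathbb B}
\newcommand{\Sol}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\artanh}{artanh}

\title{Uniqueness of minimal annuli orthogonal to two spheres}
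\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nonplanar immersed minimal annulus in $\R^3$ which meets two arbitrary spheres orthogonally along simple closed curves is part of a catenoid. If the spheres coincide, one simple boundary curve is enough, and the annulus is the critical catenoid. An example shows that one simple curve is not enough for distinct spheres. As an application, we classify the solutions of the spherical Bernoulli problem on annuli with different gradient constants on the two boundary components.
\end{abstract}

\maketitle

\section{Introduction}

The critical catenoid conjecture of Fraser and Li \cite{FL} asserts the uniqueness of the embedded free-boundary minimal annulus in the unit ball. It was recently proved by Parise and Zhu \cite{PZ} and, independently, by Chodosh and Gianocca \cite{CG}. We show that this rigidity persists when the boundary curves lie on two unrelated spheres, and that in the ball it is already forced by one boundary curve.

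\begin{theorem}\label{thm:main}
Let $\Sigma$ be a compact annulus with boundary components $\Gamma_1,\Gamma_2$. Let $X:\Sigma\to\R^3$ be a nonplanar minimal immersion which meets a round sphere $S_j$ orthogonally along $\Gamma_j$, for $j=1,2$. Suppose that either
\begin{enumerate}
\item[(i)] both boundary curves are simple, or
\item[(ii)] $S_1=S_2$ and at least one boundary curve is simple.
\end{enumerate}
Then $X$ is an embedding onto the part of a catenoid between two parallel circles.
\end{theorem}

Nothing is assumed about the centres or radii of the spheres, or about the position of the surface relative to them. Conversely, a catenoid meets some sphere orthogonally along each parallel other than its waist, so (i) is a complete classification.

\begin{corollary}\label{cor:ball}
An immersed free-boundary minimal annulus in $\overline{\B^3}$ with at least one simple boundary curve is congruent to the critical catenoid.
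\end{corollary}

The closest earlier result is that of Souam \cite{So}. He showed that an immersed free-boundary minimal annulus in the ball is embedded if \emph{both} of its boundary curves are simple, and then applied \cite{CG,PZ}. Chodosh and Gianocca proved more generally that the first Steklov eigenvalue equals $1$ for embedded free-boundary minimal surfaces of genus zero. Zhao \cite{Zh} gave a third proof of the conjecture using spinors, which applies to immersed annuli whose first Steklov eigenvalue is at least $1/2$. Minimal surfaces orthogonal to two spheres have been studied in \cite{LY,MM,To}.

All three proofs of the conjecture end with the Steklov characterisation of the critical catenoid by Fraser and Schoen \cite{FS}. When the centres differ, the three coordinate functions no longer satisfy a common Steklov condition. Our argument uses the periodic spectrum of an ordinary differential equation along the boundary instead. It does not rely on the uniqueness theorems just cited, and so it also gives a new proof of the conjecture.

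\subsection{The critical catenoid and the hypotheses}

Immersions are smooth up to the boundary. The curve $\Gamma_j$ is \emph{simple} if $X|_{\Gamma_j}$ is injective, and $X$ is \emph{nonplanar} if its image lies in no plane. The critical catenoid is the part $|s|\leq s_*$ of
\begin{equation}\label{eq:catenoid}
(\cosh s\cos\theta,\ \cosh s\sin\theta,\ s),
\end{equation}
where $s_*=\coth s_*$, rescaled so that its boundary lies on $\Sph^2$.

Some simplicity hypothesis is needed even in the ball, because of the nonrotational immersed annuli of Fern\'andez, Hauswirth and Mira \cite{FHM} and of Kapouleas and McGrath \cite{KM}. The embedded capillary annuli of \cite{FHM} show that orthogonality cannot be relaxed to a constant contact angle. One might still hope for the common generalisation of (i) and (ii), with one simple curve and two arbitrary spheres. This is false.

\begin{proposition}\label{prop:example}
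There is a nonplanar immersed minimal annulus which meets two distinct spheres orthogonally, has one simple boundary curve, and is not contained in a catenoid.
\end{proposition}

We do not decide whether one simple curve suffices for two distinct concentric spheres. Our method is specific to annuli, and it does not address the conjecture of \cite{FL} on the first Steklov eigenvalue in positive genus.

\subsection{The spherical Bernoulli problem}

Let $\Delta_0$ and $\nabla_0$ be the Laplacian and gradient of the round metric $g_0$ on $\Sph^2$.

\begin{theorem}\label{thm:bernoulli}
Let $\Omega\subset\Sph^2$ be a smooth annulus, and let $U\in C^\infty(\overline\Omega)$ satisfy $(\Delta_0+2)U=0$. Suppose that $U=0$ on $\partial\Omega$, and that $|\nabla_0U|$ equals a constant $r_j>0$ on the $j$th boundary component. Then there is $e\in\Sph^2$ such that, writing $s=\xi\cdot e$ for $\xi\in\Sph^2$,
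\[
\Omega=\{s_1<s<s_2\},\qquad U=C_1(1-s\artanh s)+C_2s
\]
for some constants $s_1,s_2,C_1,C_2$.
\end{theorem}

For $r_1=r_2$ this was proved in \cite{PZ} for positive $U$, and in \cite{So} without a sign condition. Espinar and Mar\'in \cite{EM} allowed unequal constants, and obtained rotational symmetry for positive solutions with infinitely many maximum points.

\subsection{Outline of the argument}

The frame equations of $X$ belong to a family of $2\times2$ linear systems depending on a parameter $t\in\C$. For real $t$ this is the Lawson--Bryant deformation into hyperbolic space \cite{Br}. Let $D(t)$ be half the trace of the monodromy around the annulus. If one boundary curve is simple, then $D$ behaves like the discriminant of a real Hill operator. The set $\{t\in\R:|D|\leq1\}$ is a half-line $[-\tau,\infty)$ with some gaps $(a,b)\subset(0,\infty)$ removed. Because the curve closes up, every gap satisfies
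\[
\frac1a+\frac1b<\frac1\tau .
\]

Each free boundary supplies a Hermitian form preserved by the monodromy. Comparing the two forms shows that there are finitely many gaps, and it produces a holomorphic function $f$ on the upper half-plane. On the real axis we find that $|f|=1$ where $|D|>1$, and we compute $\arg f$ where $|D|<1$. Cauchy's theorem then gives integral identities which contradict the inequality above unless there are no gaps. In that case the boundary curve attains equality in the spherical isoperimetric inequality.

The Hermitian forms are a version of Sklyanin's boundary matrices \cite{Sk}. Kilian and Smith \cite{KS} used such matrices to prove that free-boundary annuli of nonzero constant mean curvature have finite type. The compatibility of two boundary conditions in that setting was studied further by Kilian \cite{Ki} and Smith \cite{Sm}. What we add is the spectral description of a simple boundary curve, the exact formula for $\arg f$, and the inequality which closes the gaps.

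The proof of Theorem~\ref{thm:main} occupies Sections~\ref{sec:prelim}--\ref{sec:conclusion}. Theorem~\ref{thm:bernoulli} is proved in Section~\ref{sec:bernoulli}, and Proposition~\ref{prop:example} in Appendix~\ref{sec:example}.

\section{Preliminaries and notation}\label{sec:prelim}

Until the end of Section~\ref{sec:conclusion}, $X$ is as in Theorem~\ref{thm:main}, and the boundary is labelled so that $\Gamma_1$ is simple.

\subsection{Curvature line coordinates}

Identify $\Sigma$ conformally with $[x_1,x_2]\times(\R/\ell\Z)$, so that $\Gamma_j=\{x=x_j\}$. Put $z=x+iy$, and let $z_j$ be the point $(x_j,0)$. Write the metric as $p^2|dz|^2$ with $p=e^\omega$, and set $e_1=X_x/p$ and $e_2=X_y/p$. If $q_j$ is the centre of $S_j$, orthogonality means that
\begin{equation}\label{eq:free}
e_1=k_j(X-q_j)\quad\text{on }\Gamma_j
\end{equation}
for a constant $k_j\neq0$. We write
\[
c_j=|k_j|,\qquad \varepsilon_j=\sgn k_j,
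\]
so that $S_j$ has radius $1/c_j$.

Let $N$ be a unit normal. Differentiating \eqref{eq:free} in $y$ gives $X_{xy}\cdot N=0$ on $\partial\Sigma$. As in Nitsche's argument \cite{Ni}, the holomorphic function $X_{zz}\cdot N$ is then a real constant. It is nonzero because $X$ is nonplanar. After rescaling $z$ and choosing the sign of $N$, we have $X_{yy}\cdot N=-X_{xx}\cdot N=1$. The frame equations become
\begin{equation}\label{eq:frame}
\begin{aligned}
\partial_xe_1&=-\omega_ye_2-N/p,&\quad \partial_xe_2&=\omega_ye_1,&\quad \partial_xN&=e_1/p,\\
\partial_ye_1&=\omega_xe_2,& \partial_ye_2&=-\omega_xe_1+N/p,& \partial_yN&=-e_2/p.
\end{aligned}
\end{equation}
The Gauss equation and \eqref{eq:free} give the Liouville problem (compare \cite{LY})
\begin{equation}\label{eq:liouville}
\omega_{xx}+\omega_{yy}=p^{-2}\quad\text{in }\Sigma,\qquad \omega_x=k_jp\quad\text{on }\Gamma_j.
\end{equation}
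As a curve in $S_j$, the image of $\Gamma_j$ has geodesic curvature $p^{-2}>0$. Its length and total geodesic curvature are
\[
L_j=\int_0^\ell p(x_j,y)\,dy,\qquad \Theta_j=\int_0^\ell\frac{dy}{p(x_j,y)}.
\]

\begin{lemma}\label{lem:convex}
If $\Gamma_j$ is simple, then $c_jL_j<2\pi$, $\Theta_j<2\pi$, and
\[
(c_jL_j)^2+\Theta_j^2\geq4\pi^2,
\]
with equality only for a circle. In particular, $2\pi<\Theta_j+c_jL_j<4\pi$.
\end{lemma}

\begin{proof}
Rescale $S_j$ to the unit sphere. A simple closed curve of positive geodesic curvature bounds a convex disc in an open hemisphere (see, for instance, \cite[Section 8]{PZ}). Its length $c_jL_j$ is therefore less than $2\pi$. By Gauss--Bonnet, the disc has area $a=2\pi-\Theta_j$. The displayed inequality is the spherical isoperimetric inequality $(c_jL_j)^2\geq a(4\pi-a)$, in which equality holds only for circles \cite{Os}.
\end{proof}

\subsection{The linear system}

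For $t\in\C$, consider the equations $\phi_x=A\phi$ and $\phi_y=B\phi$ for $\phi=(\phi_1,\phi_2)^T$, where
\begin{align*}
A&=\frac12\begin{pmatrix}tp&-i(tp-p^{-1})-\omega_y\\-i(tp-p^{-1})+\omega_y&-tp\end{pmatrix},\\
B&=\frac12\begin{pmatrix}i(tp+p^{-1})&tp+\omega_x\\tp-\omega_x&-i(tp+p^{-1})\end{pmatrix}.
\end{align*}
Direct calculation shows that $A_y-B_x+[A,B]=0$ is equivalent to the interior equation in \eqref{eq:liouville}. The solutions on the strip $[x_1,x_2]\times\R$ thus form a two-dimensional space $\Sol_t$, which we identify with $\C^2$ by evaluation at $z_1$. In terms of $u=\phi_1-i\phi_2$ and $v=\phi_1+i\phi_2$, the system reads
\begin{equation}\label{eq:uv}
\begin{aligned}
2u_x&=p^{-1}v-i\omega_yu,&\qquad 2v_x&=(2tp-p^{-1})u+i\omega_yv,\\
2u_y&=ip^{-1}v+i\omega_xu,& 2v_y&=i(2tp+p^{-1})u-i\omega_xv.
\end{aligned}
\end{equation}
Translation by $\ell$ in $y$ acts on $\Sol_t$ by a matrix $M(t)\in\mathrm{SL}_2(\C)$, which is entire in $t$. We call its eigenvectors \emph{Floquet solutions} and its eigenvalues \emph{multipliers}, and we set $D(t)=\frac12\tr M(t)$.

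\begin{lemma}\label{lem:system}
The following statements hold.
\begin{enumerate}
\item If $\phi\in\Sol_t$ and $\psi\in\Sol_{t'}$, then $\det(\phi,\psi)$ is holomorphic in $z$. It is constant if $t=t'$.
\item For each $\phi\in\Sol_0$ there is a constant vector $V\in\R^3$ with
\[
\bigl(|\phi_1|^2-|\phi_2|^2,\ 2\Re(\bar\phi_1\phi_2),\ 2\Im(\bar\phi_1\phi_2)\bigr)=(V\cdot e_1,\ V\cdot e_2,\ V\cdot N).
\]
Moreover, $D(0)=\pm1$ and $D'(0)=0$.
\item With $\zeta=\ell\sqrt{t/2}$, we have $D(t)=\cos\zeta+O\bigl(|\zeta|^{-1}e^{|\Im\zeta|}\bigr)$ as $|t|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrices $A$ and $B$ are trace-free, and $A+iB$ does not depend on $t$. This gives (1).

At $t=0$, differentiation shows that the three quantities in (2) satisfy the same linear equations \eqref{eq:frame} as $e_1,e_2,N$. This gives $V$. These quantities are therefore periodic in $y$, so $M(0)$ preserves every line in $\C^2$. Hence $M(0)=\pm I$. Differentiating $\det M=1$ now gives $D'(0)=0$.

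For (3), eliminate $v$ from the second line of \eqref{eq:uv}. Along $\Gamma_j$ we obtain
\[
(pu_y)_y+\Bigl(\frac{tp}2+\frac1{4p}+\frac{k_j^2p^3}4-ik_jpp_y\Bigr)u=0.
\]
Thus $\sqrt p\,u$ solves Hill's equation with spectral parameter $t/2$ and a smooth periodic complex potential. The estimate is the standard one for its fundamental solutions \cite[Chapter 1]{PT}. It is uniform over bounded sets of potentials.
\end{proof}

\subsection{The boundary forms}

On $\Gamma_j$, the off-diagonal entries of $B$ are $p(t+k_j)/2$ and $p(t-k_j)/2$. It follows that the matrix $H_j(t)=\diag(t-k_j,\,-t-k_j)$ satisfies
\[
B(\bar t)^*H_j(t)+H_j(t)B(t)=0\quad\text{on }\Gamma_j.
\]
For $\psi\in\Sol_{\bar t}$ and $\phi\in\Sol_t$, the quantity
\begin{equation}\label{eq:forms}
h_j(\psi,\phi)=\bigl[(t-k_j)\bar\psi_1\phi_1-(t+k_j)\bar\psi_2\phi_2\bigr]_{x=x_j}
\end{equation}
is therefore independent of $y$, and hence invariant under the monodromy.

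For real $t$ this is a Hermitian form, and we write $h_j(\phi)=h_j(\phi,\phi)$. It is definite for $|t|<c_j$ and has signature $(1,1)$ for $|t|>c_j$. So $M(t)$ is conjugate into $\mathrm{SU}(2)$ or $\mathrm{SU}(1,1)$, respectively. In particular, $D$ is real on $\R$, and $|D|\leq1$ on $[-c_j,c_j]$. We will use three further consequences of invariance.
\begin{itemize}
\item If $|D|<1$, the two Floquet lines are $h_j$-orthogonal.
\item If $|D|>1$, both Floquet lines are $h_j$-null.
\item If $|D|=1$ and $|t|>c_j$, there is an $h_j$-null Floquet solution.
\end{itemize}
Finally, $B$ is triangular on $\Gamma_j$ when $t=\pm c_j$, so
\begin{equation}\label{eq:triangular}
D(\pm c_j)=\cos\frac{\Theta_j\pm c_jL_j}2.
\end{equation}

\section{The spectrum of a simple boundary curve}\label{sec:spectrum}

In this section, we locate all zeros of $D^2-1$. The Hill potential is complex, so these zeros are not automatically real. We will find enough real zeros to exhaust the count given by Rouch\'e's theorem.

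For $t\geq c_j$, consider along $\Gamma_j$ the equation
\begin{equation}\label{eq:prufer}
\vartheta_y=p^{-1}+tp-\sqrt{t^2-c_j^2}\,p\sin\vartheta .
\end{equation}
Its rotation number $\rho_j(t)=\lim_{n\to\infty}\vartheta(n\ell)/(2\pi n)$ does not depend on the solution, and it is continuous in the coefficients. At the endpoint,
\begin{equation}\label{eq:rho-start}
2\pi\rho_j(c_j)=\Theta_j+c_jL_j.
\end{equation}

\begin{lemma}\label{lem:rotation}
Let $t>c_j$. The multiplier of a Floquet solution with $h_j(\phi)\geq0$ has argument $\pi\rho_j(t)$ modulo $2\pi$. Consequently, $\rho_j(t)\in\Z$ if and only if $|D(t)|\geq1$, and in that case $\sgn D(t)=(-1)^{\rho_j(t)}$.
\end{lemma}

\begin{proof}
For a nonzero null solution, we have along $\Gamma_j$
\[
\frac{\phi_1}{\phi_2}=\sqrt{\frac{t+k_j}{t-k_j}}\,e^{i\vartheta}.
\]
The equation $\phi_y=B\phi$ shows that $\vartheta$ solves \eqref{eq:prufer} and that $(\arg\phi_1)_y=\vartheta_y/2$. Thus $\arg\phi_1$ increases on average by $\pi\rho_j$ per period.

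For any nonzero solution with $h_j(\phi)\geq0$, the component $\phi_1$ never vanishes along $\Gamma_j$. The quotient $\phi_1(y)/\phi_1(0)$ is then a nonvanishing affine function of $\phi_2(0)/\phi_1(0)$, which ranges over a closed disc. The increments of $\arg\phi_1$ for two such solutions therefore differ by less than $\pi$. This proves the first assertion. The second follows because a Floquet solution with $h_j(\phi)\geq0$ always exists.
\end{proof}

\begin{proposition}[Bands and gaps]\label{prop:spectrum}
The zeros of $D^2-1$, listed with multiplicity, are real and have the form
\[
-\tau<0=0<a_2\leq b_2<a_3\leq b_3<\cdots,
\]
with $D(-\tau)=1$, $D(0)=-1$ and $D(a_m)=D(b_m)=(-1)^m$. Moreover, $c_1,c_2\leq\tau<a_2$, and
\begin{equation}\label{eq:gap-bound}
\frac1{a_m}+\frac1{b_m}<\frac1\tau\qquad(m\geq2).
\end{equation}
Whenever $\Gamma_j$ is simple, $1<\rho_j<2$ on $[c_j,a_2)$ and $m<\rho_j<m+1$ on $(b_m,a_{m+1})$.
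\end{proposition}

\begin{proof}
Let $\Gamma_j$ be simple, and omit the index $j$. Define $t_n>0$ by $\ell\sqrt{t_n/2}=(n+\frac12)\pi$, and take $n$ large. By Lemma~\ref{lem:system}(3) and Rouch\'e's theorem, the numbers of zeros of $D-1$ and $D+1$ in $|t|<t_n$ are, respectively,
\begin{equation}\label{eq:count}
1+2\,\#\{m\text{ even}:2\leq m\leq n\},\qquad 2+2\,\#\{m\text{ odd}:2\leq m\leq n\}.
\end{equation}

We claim that $n<\rho(t_n)<n+1$. The boundary equation, Lemma~\ref{lem:rotation} and the asymptotics of $D$ make sense for any smooth positive $\ell$-periodic function $p$. Deform $p$ linearly to the constant $1$. By uniformity of the asymptotics, $|D(t_n)|<1$ throughout, so $\rho(t_n)$ is never an integer. For $p\equiv1$ we have
\[
\rho(t_n)=\frac{\ell}{2\pi}\sqrt{2t_n+1+c^2}=n+\tfrac12+o(1).
\]
This proves the claim. On the other hand, $1<\rho(c)<2$ by \eqref{eq:rho-start} and Lemma~\ref{lem:convex}.

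For $2\leq m\leq n$, the set $Z_m=\{t\in(c,t_n):\rho(t)=m\}$ is therefore compact and nonempty. By Lemma~\ref{lem:rotation}, each of its boundary points is a zero of $D-(-1)^m$, and an isolated point is a multiple zero. So $Z_m$ accounts for at least two zeros, and for at least four if it is disconnected.

In \eqref{eq:count} this leaves room for at most one further zero of $D-1$ and two of $D+1$. By Lemma~\ref{lem:system}(2), the origin is a multiple zero of $D^2-1$. It must then be a double zero of $D+1$. Since $D\to+\infty$ as $t\to-\infty$, there is also a zero $-\tau<0$ of $D-1$. All zeros are now accounted for.

It follows that each $Z_m$ is an interval $[a_m,b_m]$, possibly a point, and that $\rho$ does not take the value $1$ on $(c,t_n)$. Continuity of $\rho$ gives the ordering of these intervals and the stated bounds for $\rho$. Now let $n\to\infty$. Since $D>1$ on $(-\infty,-\tau)$ and $|D|\leq1$ on $[-c_i,c_i]$, we have $c_i\leq\tau$ for $i=1,2$.

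The entire function $D-1$ has order at most $1/2$. Hadamard's theorem gives
\[
D(t)-1=-2\Bigl(1+\frac t\tau\Bigr)\prod_{m\text{ even}}\Bigl(1-\frac t{a_m}\Bigr)\Bigl(1-\frac t{b_m}\Bigr).
\]
As $D'(0)=0$, we obtain
\[
\frac1\tau=\sum_{m\text{ even}}\Bigl(\frac1{a_m}+\frac1{b_m}\Bigr).
\]
This proves \eqref{eq:gap-bound} for $m=2$, hence for every $m\geq2$, and it shows that $a_2>\tau$.
\end{proof}

A nonempty interval $(a_m,b_m)$ will be called a \emph{gap}. The components of
\[
E=\{t\in\R:|D(t)|\leq1\}=[-\tau,\infty)\setminus\bigcup_m(a_m,b_m)
\]
will be called \emph{bands}.

Let $\sqrt{1-D^2}$ be the branch which is holomorphic in the upper half-plane, continuous up to $\R$, and positive on $(-\tau,0)$. Denote by $\phi^\pm$ Floquet solutions with multipliers
\[
\mu_\pm=D\pm i\sqrt{1-D^2}.
\]
For real $t$ with $|D(t)|<1$, define
\begin{equation}\label{eq:sigma}
\sigma_j(t)=\begin{cases}0,&|t|\leq c_j,\\ \sgn h_j(\phi^+),&|t|>c_j,\end{cases}
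\qquad\quad \chi=\varepsilon_2\sigma_2-\varepsilon_1\sigma_1.
\end{equation}
The square root is negative on $(0,a_2)$ and has sign $(-1)^m$ on $(b_m,a_{m+1})$. If $\Gamma_j$ is simple, these are also the signs of $\sin\pi\rho_j$, so that $\mu_+=e^{i\pi\rho_j}$. Lemma~\ref{lem:rotation} then gives
\begin{equation}\label{eq:sigma-simple}
\sigma_j(t)=1\quad\text{for }t>c_j,\qquad\text{whenever $\Gamma_j$ is simple.}
\end{equation}

\section{Comparing the two boundary forms}\label{sec:compare}

We now bring in the second boundary condition. Its first effect is to exclude gaps near infinity.

\begin{lemma}\label{lem:finite}
For all large real $t$, we have $h_2(\phi)>h_1(\phi)$ for every nonzero $\phi\in\Sol_t$. In particular, there are only finitely many gaps.
\end{lemma}

\begin{proof}
Let $k(x)$ be the affine function with $k(x_j)=k_j$, and set
\[
h=t\Re(\bar uv)-\tfrac12k(x)\bigl(|u|^2+|v|^2\bigr).
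\]
Then $h=h_j(\phi)$ at $z_j$. Along $y=0$, the equations \eqref{eq:uv} give
\[
h_x=t^2p|u|^2+\frac t{2p}|v|^2+O\bigl(t|u|^2+t|u||v|+|v|^2\bigr).
\]
Since $2t|u||v|\leq t^{3/2}|u|^2+t^{1/2}|v|^2$, this is positive for large $t$. In a gap, a Floquet solution is null for both forms, so a gap cannot contain large values of $t$.
\end{proof}

For $t\neq\pm c_1$, define an endomorphism $K(t)$ of $\Sol_t$ by $h_2(\psi,\phi)=h_1(\psi,K\phi)$. If $T(t)\in\mathrm{SL}_2(\C)$ is the matrix taking $\phi(z_1)$ to $\phi(z_2)$, then
\begin{equation}\label{eq:K}
K(t)=H_1(t)^{-1}\,T(\bar t)^*\,H_2(t)\,T(t),\qquad \det K(t)=\frac{t^2-c_2^2}{t^2-c_1^2}.
\end{equation}
Thus $K$ is meromorphic. It commutes with $M$, since both forms are invariant. Its eigenvalues on $\phi^\pm$ are
\begin{equation}\label{eq:nu}
\nu_\pm=\frac12\tr K\pm\frac{\tr\bigl(K(M-DI)\bigr)}{2i\sqrt{1-D^2}}.
\end{equation}
The function that we will study is
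\[
f=\nu_+/\nu_-.
\]

\begin{proposition}\label{prop:f}
The function $f$ is holomorphic and nonzero in the upper half-plane. It extends continuously and without zeros to $\R$, except possibly at those points $\pm c_j$ which differ from $-\tau$. Near these points it is meromorphic. Moreover:
\begin{enumerate}
\item We have $|f|=1$ on $\R\setminus E$. At real points where $|D|<1$,
\[
f=Q_2/Q_1,\qquad Q_j=h_j(\phi^+)/h_j(\phi^-).
\]
\item As $t\to0$, we have $f=1+O(t)$. If $q_1=q_2$, then $f=1+O(t^2)$.
\item The branch of $\log f$ vanishing at $0$ is $O(|t|^{1/2})$ at infinity, and is not identically zero.
\item Each $\sigma_j$ extends to a locally constant function on $E\setminus\{\pm c_j\}$, and $\sigma_j(t)=1$ for large $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:nu}, the functions $\nu_\pm$ continue meromorphically across $\R$ away from the simple zeros of $D^2-1$. Near a simple zero $t_*$ they are meromorphic in $\sqrt{t-t_*}$, and changing the sign of this root exchanges them. It therefore replaces $f$ by $1/f$, so $f$ has no zero or pole at $t_*$. Away from $\pm c_1,\pm c_2$, the matrix $K$ is holomorphic and invertible, so its eigenvalues are finite and nonzero. This proves the opening assertions.

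On $\R\setminus E$, the solutions $\phi^\pm$ form a null basis for both forms. Hence
\begin{equation}\label{eq:nu-gap}
\nu_+=\frac{h_2(\phi^-,\phi^+)}{h_1(\phi^-,\phi^+)}=\overline{\nu_-}.
\end{equation}
Where $|D|<1$, we have instead $\nu_\pm=h_2(\phi^\pm)/h_1(\phi^\pm)$. This proves (1).

For (2), let $t$ be real and keep $\phi(z_1)$ fixed. The linear system gives
\[
d|\phi|^2=tp\bigl[(|\phi_1|^2-|\phi_2|^2)\,dx+2\Re(\bar\phi_1\phi_2)\,dy\bigr]=t\,V\cdot dX+O(t^2),
\]
where $V$ is the vector in Lemma~\ref{lem:system}(2). Using \eqref{eq:free}, we find
\begin{align*}
h_j(\phi)&=t\,V\cdot e_1(z_j)-k_j|\phi(z_j)|^2+O(t^2)\\
&=-k_j\bigl[|\phi(z_1)|^2+t\,V\cdot(q_j-X(z_1))\bigr]+O(t^2).
\end{align*}
Thus $K=(k_2/k_1)I+O(t)$, and the error is $O(t^2)$ if $q_1=q_2$.

Next, replace $v$ by $|t|^{-1/2}v$ in \eqref{eq:uv}. Gr\"onwall's inequality gives $\|T(t)\|\leq e^{C\sqrt{|t|}}$ for large $|t|$. Since $\det K\to1$, it follows that $\log|f|=O(|t|^{1/2})$. By Lemma~\ref{lem:finite}, $D^2-1$ has only finitely many simple zeros. Hence $f$ is a holomorphic nonvanishing function of $\sqrt t$ near infinity, and the bound holds on both sheets. Write $f=(\sqrt t)^ne^{G}$, with $n\in\Z$ and $G$ holomorphic in $\sqrt t$. The bound on $\Re G$ shows that $G$ has at most a simple pole at infinity. This is the growth estimate in (3).

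For large real $t$ with $|D|<1$, we have $h_1(\phi^+)>0>h_1(\phi^-)$ by \eqref{eq:sigma-simple}. Lemma~\ref{lem:finite} gives $\nu_+>1>\nu_-$. So $f\not\equiv1$, and $\sigma_2=1$ there.

Finally, $\sigma_j$ is locally constant where $|D|<1$ and $t\neq\pm c_j$, and it vanishes near $0$. Near a double zero $a_m=b_m$ we have $\sigma_1=1$ and $\sigma_2=\sgn\nu_+$, which is constant. This proves (4).
\end{proof}

\section{The phase on the bands}\label{sec:phase}

On $E$ the function $f$ is real, so $\arg f=\Im\log f$ is an integer multiple of $\pi$. In this section, we determine that integer. The main step is the argument principle on $\Sigma$, which uses the regularity of the surface between its two boundary curves.

\begin{proposition}[Phase formula]\label{prop:phase}
For $t\in E\setminus\{\pm c_1,\pm c_2\}$,
\begin{equation}\label{eq:phase}
\arg f(t)=-\pi\sgn(t)\,\chi(t).
\end{equation}
\end{proposition}

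\begin{proof}
\emph{Step 1: the first band.} Both sides vanish near $0$. On the band containing $0$, they can change only at a point $t_*=\pm c_j$ with $t_*\neq-\tau$. There $|D|<1$, so we may choose $\phi^\pm$ analytically in $t$. By orthogonality,
\[
h_j(\phi^+)h_j(\phi^-)=(c_j^2-t^2)\,|\det(\phi^+,\phi^-)|^2.
\]
Both factors on the left have sign $-\varepsilon_j$ for $|t|<c_j$, and exactly one has a simple zero at $t_*$. It is the first factor precisely when $\sigma_j=\varepsilon_j$ just beyond $t_*$. Thus $Q_j$ has order $\varepsilon_j\sigma_j$ at $t_*$.

As $t$ moves away from $0$ and passes above $t_*$, the argument of $t-t_*$ changes by $-\pi\sgn t_*$. Since $f=Q_2/Q_1$, this proves \eqref{eq:phase} on the first band.

Both sides of \eqref{eq:phase} are constant on every other band. Fix a gap $(a,b)$, and use superscripts $a,b$ for the values of $\sigma_j$ and $\chi$ at its endpoints. It remains to prove that
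\begin{equation}\label{eq:jump}
\arg f(b)-\arg f(a)=-\pi(\chi^b-\chi^a).
\end{equation}

\emph{Step 2: a loop of Floquet solutions.} Set
\[
t(\alpha)=\frac{a+b}2-\frac{b-a}2\cos\alpha.
\]
This maps the region $0<\Re\alpha<\pi$, $\Im\alpha>0$ onto the upper half-plane. Since $a$ and $b$ are simple zeros of $D^2-1$, the function $\mu_+(t(\alpha))$ continues to a $2\pi$-periodic holomorphic function $\mu(\alpha)$ near $\R$. It is real on $\R$, satisfies $\mu(-\alpha)=1/\mu(\alpha)$, and has nonzero derivative at $0$ and $\pi$. Also $M\neq\pm I$ at $a$ and $b$, since otherwise $D'$ would vanish there.

The kernel of $M(t(\alpha))-\mu(\alpha)I$ is therefore a line depending holomorphically on $\alpha$. For real $\alpha$ it is null for both forms, so its nonzero elements have nonvanishing components on $\partial\Sigma$. Let $\phi(\alpha)$ be the element with second component $1$ at $z_1$. For real $\alpha$, we can write
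\begin{equation}\label{eq:polar}
\phi(\alpha)(z_j)=g_j(\alpha)\begin{pmatrix}\sqrt{t+k_j}\;e^{i\vartheta_j(\alpha)/2}\\ \sqrt{t-k_j}\;e^{-i\vartheta_j(\alpha)/2}\end{pmatrix},
\end{equation}
where $t=t(\alpha)$, $g_j\neq0$, and $\vartheta_j$ is real and analytic. Over one period, $\vartheta_j$ increases by $2\pi m_j$ for an integer $m_j$, and $g_j$ is multiplied by $\pm1$. We write $[\arg g]$ for the increment of the argument of a function $g$ over one period.

For $0<\alpha<\pi$, we may take $\phi^\pm=\phi(\pm\alpha)$. Then
\begin{equation}\label{eq:pairing}
0\neq h_j(\phi^-,\phi^+)=2i(t^2-c_j^2)\,\overline{g_j(-\alpha)}\,g_j(\alpha)\,\sin\frac{\vartheta_j(\alpha)-\vartheta_j(-\alpha)}2.
\end{equation}
By \eqref{eq:nu-gap}, $f=\nu_+/\overline{\nu_+}$ on the gap. Consequently,
\begin{equation}\label{eq:jump-g}
\arg f(b)-\arg f(a)=2[\arg g_2]-2[\arg g_1].
\end{equation}

\emph{Step 3: the integers $m_j$.} At $\alpha=0$ and $\alpha=\pi$ we have $t'(\alpha)=0$. There $\partial_\alpha\phi$ belongs to $\Sol_t$, and $(M-\mu I)\partial_\alpha\phi=\mu'\phi\neq0$. It follows that
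\begin{equation}\label{eq:jordan}
\det(\phi,\partial_\alpha\phi)\text{ is a nonzero constant on the strip, for }\alpha=0,\pi.
\end{equation}
In particular, $\vartheta_j'(0)$ and $\vartheta_j'(\pi)$ are nonzero.

The identity $\phi_1/\phi_2=\sqrt{(t+k_j)/(t-k_j)}\,e^{i\vartheta_j}$ at $z_j$ continues to complex $\alpha$. For small $s>0$, the values $\alpha=is$ and $\alpha=\pi+is$ give $\phi^+$ on the two adjacent bands. There $h_j(\phi^+)$ has the sign of $|e^{i\vartheta_j}|-1$. Hence
\begin{equation}\label{eq:theta-sign}
\sgn\vartheta_j'(0)=-\sigma_j^a,\qquad \sgn\vartheta_j'(\pi)=-\sigma_j^b.
\end{equation}
By \eqref{eq:pairing}, the function $\vartheta_j(\alpha)-\vartheta_j(-\alpha)$ avoids $2\pi\Z$ on $(0,\pi)$. It therefore stays strictly between $0$ and $-2\pi\sigma_j^a$. At $\alpha=\pi$ it equals $2\pi m_j$, and its derivative has sign $-\sigma_j^b$. Thus
\begin{equation}\label{eq:m}
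m_j=-\tfrac12(\sigma_j^a+\sigma_j^b).
\end{equation}

\emph{Step 4: the argument principle.} For $0<\alpha<2\pi$, define
\[
W(\alpha,z)=\frac{\det\bigl(\phi(0)(z),\phi(\alpha)(z)\bigr)}{\sin(\alpha/2)}.
\]
By \eqref{eq:jordan}, $W$ extends continuously to $\alpha=0$ and $\alpha=2\pi$, where it is nonzero and independent of $z$. It is holomorphic in $z$ by Lemma~\ref{lem:system}(1), and it is multiplied by a nonzero constant under $y\mapsto y+\ell$.

Put $\delta=\vartheta_j(\alpha)-\vartheta_j(0)$. From \eqref{eq:polar},
\begin{equation}\label{eq:W}
\sin(\alpha/2)\,W(\alpha,z_j)=g_j(0)g_j(\alpha)\bigl(\lambda_+e^{-i\delta/2}-\lambda_-e^{i\delta/2}\bigr),
\end{equation}
where
\[
\lambda_\pm=\sqrt{(a\pm k_j)(t\mp k_j)},\qquad \lambda_+^2-\lambda_-^2=2k_j(t-a).
\]
Since $t>a$ for $0<\alpha<2\pi$, we have $W(\alpha,z_j)\neq0$. The same calculation applies at every point of $\partial\Sigma$. The number of zeros of $W(\alpha,\cdot)$ in $\Sigma$ is therefore independent of $\alpha$, and it vanishes at $\alpha=0$. So $W$ has a continuous logarithm on the product of $[0,2\pi]$ with the strip. This logarithm is independent of $z$ at $\alpha=0$ and $\alpha=2\pi$. We conclude that
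\begin{equation}\label{eq:W-equal}
[\arg W(\cdot,z_1)]=[\arg W(\cdot,z_2)].
\end{equation}

Suppose that $k_j>0$. The last factor in \eqref{eq:W} equals $e^{-i\delta/2}(\lambda_+-\lambda_-e^{i\delta})$, and $\lambda_+-\lambda_-e^{i\delta}$ has positive real part on $(0,2\pi)$. At both endpoints $\lambda_+-\lambda_-$ vanishes to second order, while $\delta'$ has sign $-\sigma_j^a$. Hence the argument of $\lambda_+-\lambda_-e^{i\delta}$ runs from $\pi\sigma_j^a/2$ to $-\pi\sigma_j^a/2$. By \eqref{eq:m}, the argument of the last factor in \eqref{eq:W} increases by
\[
-\pi m_j-\pi\sigma_j^a=\tfrac\pi2(\sigma_j^b-\sigma_j^a).
\]
If $k_j<0$, write that factor as $-e^{i\delta/2}(\lambda_--\lambda_+e^{-i\delta})$ to obtain the opposite increment. In both cases,
\[
[\arg W(\cdot,z_j)]=[\arg g_j]+\tfrac\pi2\varepsilon_j(\sigma_j^b-\sigma_j^a).
\]
Together with \eqref{eq:jump-g} and \eqref{eq:W-equal}, this proves \eqref{eq:jump}.
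\end{proof}

\section{Closing the gaps}\label{sec:gaps}

In this section, we prove that there are no gaps. Suppose to the contrary that there are $n\geq1$ of them. Denote them by $(a^1,b^1),\dots,(a^n,b^n)$ in increasing order, and set
\[
R(t)=(t+\tau)\prod_{i=1}^n(a^i-t)(b^i-t).
\]
Let $\sqrt R$ be the branch on the closed upper half-plane which is positive at $0$. It is real on $E$ and imaginary on $\R\setminus E$.

\begin{lemma}[Moment identities]\label{lem:moments}
The step function $\chi$ is nonzero on some interval in $E$. For every real polynomial $P$ of degree at most $n-1$,
\begin{equation}\label{eq:moment1}
\int_E\frac{\chi P}{\sqrt R}\,\frac{dt}{|t|}=0.
\end{equation}
If $q_1=q_2$, then for every real polynomial $P$ of degree at most $n$,
\begin{equation}\label{eq:moment2}
\int_E\frac{\chi P}{t\sqrt R}\,\frac{dt}{|t|}=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $F=(\log f)/\sqrt R$. By Propositions~\ref{prop:f} and \ref{prop:phase},
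\[
\Im F=0\quad\text{on }\R\setminus E,\qquad \Im F=-\frac{\pi\sgn(t)\chi}{\sqrt R}\quad\text{on }E,
\]
and $F=O(|t|^{-n})$ at infinity. On $\R$ the function $F$ has finitely many singularities, with at worst logarithmic or inverse square root growth.

If $\chi$ vanished almost everywhere, Schwarz reflection would extend $F$ to an entire function tending to zero. This contradicts Proposition~\ref{prop:f}(3).

The function $PF/t$ is bounded near $0$ by Proposition~\ref{prop:f}(2), and it is $O(|t|^{-2})$ at infinity. Its integral over $\R$ vanishes by Cauchy's theorem, and the imaginary part gives \eqref{eq:moment1}. If $q_1=q_2$, the same reasoning applies to $PF/t^2$.
\end{proof}

When the spheres coincide, the additional identities replace the simplicity of $\Gamma_2$.

\begin{lemma}\label{lem:one-sphere}
Under either hypothesis of Theorem~\ref{thm:main}, $\sigma_j=1$ on $E\cap(c_j,\infty)$ for $j=1,2$.
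\end{lemma}

\begin{proof}
By \eqref{eq:sigma-simple}, we need only treat $\sigma_2$ in case (ii). Then $q_1=q_2$ and $c_1=c_2=c$. The function $\chi$ vanishes on $(-c,c)$, and it is constant on each of the $n+2$ intervals
\[
(-\tau,-c),\quad(c,a^1),\quad(b^1,a^2),\quad\dots,\quad(b^n,\infty),
\]
the first of which may be empty. On each of them $t\sqrt R$ has a fixed sign.

Suppose that $\chi$ vanishes on one of the last $n+1$ intervals. Then $\chi/(t\sqrt R)$ changes sign at most $n$ times on $E$. Choose $P$ with one zero for each sign change, placed between the relevant intervals. The integrand in \eqref{eq:moment2} then has one sign and is not identically zero, which is impossible.

Thus $\chi=\varepsilon_2\sigma_2-\varepsilon_1$ is nonzero throughout $E\cap(c,\infty)$. This forces $\sigma_2=-\varepsilon_1\varepsilon_2$ on that whole set. By Proposition~\ref{prop:f}(4), this constant is $1$.
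\end{proof}

\begin{theorem}\label{thm:no-gaps}
Under either hypothesis of Theorem~\ref{thm:main}, $a_m=b_m$ for every $m\geq2$.
\end{theorem}

\begin{proof}
We continue to assume that $n\geq1$. In \eqref{eq:moment1} take $P=\prod_{i<n}(a^i-t)$, and put $w=P/\sqrt R$. Write $(a,b)$ for the last gap. On $(-\tau,\tau)$,
\[
w(t)=\frac1{\sqrt{r(t)}}\prod_{i<n}\sqrt{\frac{a^i-t}{b^i-t}},\qquad r(t)=(t+\tau)(a-t)(b-t).
\]
Each factor in the product is positive and decreasing. Moreover, \eqref{eq:gap-bound} gives
\[
r(t)-r(-t)=2t\bigl(t^2+ab-\tau(a+b)\bigr)>0\qquad(t>0).
\]
Consequently,
\begin{equation}\label{eq:key}
0<w(t)<w(-t)\qquad(0<t<\tau).
\end{equation}

The function $w$ is holomorphic in the upper half-plane and is $O(|t|^{-3/2})$ at infinity. Hence the principal value of $\int_\R w\,dt/t$ equals $i\pi w(0)$. Taking real parts gives
\begin{equation}\label{eq:pv}
\mathrm{p.v.}\int_Ew(t)\,\frac{dt}t=0.
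\end{equation}

Let $\eta_j=\pm1$ be the value of $\sigma_j$ on $(-\tau,-c_j)$, chosen arbitrarily if $c_j=\tau$. By Lemma~\ref{lem:one-sphere} and \eqref{eq:pv},
\[
\int_E\sigma_jw\,\frac{dt}{|t|}=\int_{E\cap(c_j,\infty)}w(t)\,\frac{dt}t+\eta_j\int_{c_j}^\tau w(-t)\,\frac{dt}t=J(c_j,\eta_j),
\]
where, for $0<c\leq\tau$ and $\eta=\pm1$,
\[
J(c,\eta)=\int_0^c\bigl(w(-t)-w(t)\bigr)\frac{dt}t+(1+\eta)\int_c^\tau w(-t)\,\frac{dt}t.
\]
By \eqref{eq:key}, the function $J(\cdot,-1)$ is positive and strictly increasing, and $J(\cdot,1)$ is strictly decreasing. They agree at $c=\tau$. It follows that $J>0$, that the value of $J$ determines $c$, and that it also determines $\eta$ when $c<\tau$.

Now \eqref{eq:moment1} says that
\[
\varepsilon_2J(c_2,\eta_2)=\varepsilon_1J(c_1,\eta_1).
\]
Therefore $\varepsilon_1=\varepsilon_2$, $c_1=c_2$ and $\sigma_1=\sigma_2$. Then $\chi=0$, contrary to Lemma~\ref{lem:moments}.
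\end{proof}

\section{Rotational symmetry and uniqueness}\label{sec:conclusion}

Once there are no gaps, we can compute $D$ explicitly and recover the boundary curve from \eqref{eq:triangular}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:no-gaps}, we can write $1-D^2=(t+\tau)G^2$ with $G$ entire. Substitute $t=\zeta^2-\tau$. Then $\mu(\zeta)=D+i\zeta G$ is an entire function of exponential type, with $\mu(\zeta)\mu(-\zeta)=1$ and $\mu(0)=1$. It has no zeros, so $\mu=e^{i\gamma\zeta}$ and $D=\cos\gamma\zeta$ for a constant $\gamma$. The first zero of $D+1$ is at $t=0$, so
\[
D(t)=\cos\bigl(\pi\sqrt{1+t/\tau}\bigr).
\]

Compare this with \eqref{eq:triangular}. By Lemma~\ref{lem:convex} and $c_1\leq\tau$, both $(\Theta_1+c_1L_1)/2$ and $\pi\sqrt{1+c_1/\tau}$ lie in $(\pi,2\pi)$. Similarly, both $|\Theta_1-c_1L_1|/2$ and $\pi\sqrt{1-c_1/\tau}$ lie in $[0,\pi)$. Cosine is injective on these intervals, so
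\[
(\Theta_1\pm c_1L_1)^2=4\pi^2(1\pm c_1/\tau).
\]
Adding the two identities gives $\Theta_1^2+(c_1L_1)^2=4\pi^2$. By Lemma~\ref{lem:convex}, $X(\Gamma_1)$ is a circle, and $p$ is constant along it.

Let $O_s$ be the rotation about the axis of this circle such that $X(x_1,y+s)=O_sX(x_1,y)$. It fixes $q_1$. By \eqref{eq:free}, the harmonic maps $X(x,y+s)$ and $O_sX(x,y)$ have the same Cauchy data on $\Gamma_1$, so they coincide. Thus $X$ is a nonplanar minimal surface of revolution.

Up to a similarity of $\R^3$, it is therefore given by \eqref{eq:catenoid}, with $s$ and $\theta$ affine functions of $x$ and $y$. Since $\Gamma_1$ is simple, each parallel is traversed once, and $X$ is an embedding.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
The boundary has geodesic curvature $1$ in $\Sigma$, so the annulus is nonplanar by Gauss--Bonnet. By Theorem~\ref{thm:main}, it is similar to a part $s_1\leq s\leq s_2$ of \eqref{eq:catenoid}.

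The sphere orthogonal to the catenoid along the parallel $s\neq0$ has its centre at height $s-\coth s$, and its radius is $|\sinh s|+1/|\sinh s|$. Equality of the centres forces $s_1<0<s_2$ and
\[
|s_1|+s_2=\coth|s_1|+\coth s_2.
\]
Equality of the radii gives either $|s_1|=s_2$ or $\sinh|s_1|\sinh s_2=1$. In the second case the right-hand side above equals $\cosh s_2+\cosh s_1$, which exceeds $|s_1|+s_2$. Hence $s_2=-s_1=s_*$.
\end{proof}

\section{Spherical Bernoulli solutions with unequal constants}\label{sec:bernoulli}

We use the classical correspondence between solutions of $(\Delta_0+2)U=0$ and minimal surfaces with support function $U$, as in \cite{EM,PZ,So}.

\begin{proof}[Proof of Theorem~\ref{thm:bernoulli}]
Set $X(\xi)=\nabla_0U(\xi)+U(\xi)\xi$. Its differential is the trace-free Codazzi tensor $\mathsf B=\nabla_0^2U+Ug_0$. Where $\mathsf B\neq0$, the map $X$ is a minimal immersion with unit normal $\xi$; see \cite[Section 8]{PZ}.

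On the $j$th boundary component, $X=\pm r_j\nu$, where $\nu$ is the unit conormal of $\Omega$. Differentiating along the boundary shows that its tangent is an eigenvector of $\mathsf B$. The eigenvalue is $\pm r_j\kappa$, where $\kappa$ is the geodesic curvature of $\partial\Omega$. The holomorphic quadratic differential associated with $\mathsf B$ is thus real along the boundary. In conformal cylinder coordinates, it follows that $\mathsf B=m(dx^2-dy^2)$ for a real constant $m$.

If $m=0$, both boundary components would be great circles, and they would intersect. So $m\neq0$, the map $X$ is a nonplanar minimal immersion, and $\kappa$ never vanishes. Each component of $\partial\Omega$ is then a strictly convex curve, and its polar curve $\pm\nu$ is simple \cite[Section 8]{PZ}.

On the boundary we have $|X|=r_j$ and $X\cdot\xi=U=0$. Thus $X$ meets two spheres centred at the origin orthogonally. By Theorem~\ref{thm:main}(i), its image is part of a catenoid, whose axis $\R e$ passes through their centre. The Gauss image $\Omega$ and the support function $U$ are invariant under rotation about this axis. Finally, the solutions of $(1-s^2)U''-2sU'+2U=0$ are spanned by $s$ and $1-s\artanh s$.
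\end{proof}

\appendix
\section{One simple boundary curve and two spheres}\label{sec:example}

The example is a minimal surface foliated by spherical curvature lines. The differential equations below are a rescaling of those used by Wente \cite{We} and in \cite{FHM}. We use a solution which is close to a plane.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
For $\lambda>0$, write
\[
C(P)=\tfrac12(P-1)(2-P)(1+\lambda P)=-2JP^3+\gamma P^2+2IP-1,
\]
so that $J=\lambda/4>0$. Let $P_0(y)\in[1,2]$ be a nonconstant smooth periodic solution of $(P_0')^2=C(P_0)$. The integral of $1/P_0$ over one period is $2\int_1^2dP/(P\sqrt C)$. It tends to $2\pi$ as $\lambda\to0$ and to $0$ as $\lambda\to\infty$. Fix $\lambda$ so that it equals $\pi$, and let $\ell$ be twice the period.

For $0\leq\delta<1$, let $\alpha(x),\beta(x)$ solve
\[
\alpha''=-(\gamma+8\alpha\beta)\alpha,\qquad \beta''=-(\gamma+8\alpha\beta)\beta-2\delta^2\alpha,
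\]
with $\alpha(0)=0$, $\alpha'(0)=J$, $\beta(0)=\sqrt{1-\delta^2}$ and $\beta'(0)=I$.

First take $\delta=0$, and put $w=\alpha\beta$. Differentiation shows that $\alpha'\beta-\alpha\beta'=J$ and $\alpha'\beta'+\gamma w+4w^2=JI$. Hence
\[
(w')^2=J^2+4w\alpha'\beta'=-J^2C(-2w/J).
\]
So $w$ oscillates between the simple roots $-J/2$ and $J/(2\lambda)$. At the two zeros of $w$ adjacent to $x=0$, we have $w'=-J$. This gives $\alpha\beta'=-J$, so these points are simple zeros of $\beta$ at which $\alpha\neq0$. For small $\delta>0$, the function $\beta$ therefore has nearby zeros $x_1<0<x_2$. It is positive between them, and $\alpha\neq0$ on $[x_1,x_2]\setminus\{0\}$.

Fix such a $\delta$. Solve $P_x=\alpha P^2+\beta$ with $P(0,y)=P_0(y)$, and set
\[
Q(x,P)=-\alpha^2P^4-2\alpha'P^3+(\gamma+6\alpha\beta)P^2+2\beta'P-\beta^2-\delta^2.
\]
The equations for $\alpha,\beta$ give the polynomial identity $Q_x+(\alpha P^2+\beta)Q_P=4\alpha PQ$. Thus $Z=P_y^2-Q(x,P)$ satisfies $Z_x=4\alpha PZ$. It vanishes at $x=0$, so $P_y^2=Q(x,P)$ everywhere. Now $Q<0$ at $P=0$, and $Q<0$ for large $P$ when $\alpha\neq0$. It follows that $P$ exists and is positive for all $x\in[x_1,x_2]$.

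Differentiating the two first-order equations for $P$ gives
\begin{align*}
(\log P)_{xx}&=\alpha'P+\beta'/P+\alpha^2P^2-\beta^2/P^2,\\
(\log P)_{yy}&=-\alpha'P-\beta'/P-\alpha^2P^2+(\beta^2+\delta^2)/P^2.
\end{align*}
The second identity holds first on the dense set where $P_y\neq0$, and then everywhere by continuity. So $p=P/\delta$ satisfies \eqref{eq:liouville} with $k_j=\delta\alpha(x_j)\neq0$. Integrating \eqref{eq:frame} produces a nonplanar minimal immersion $X$ of the strip. Along $x=x_j$ the vector $X-e_1/k_j$ is constant, so $X$ meets a sphere orthogonally there.

Along $x=0$, the unit vector $\delta e_1+\beta(0)N$ is constant, and the frame rotates about it with angular speed $1/P_0$. It turns through $\pi$ in each period of $P_0$, so $X_y(0,y+\ell/2)=-X_y(0,y)$. Both the curve and the frame therefore close after time $\ell$. Since $p$ is $\ell$-periodic, $X$ descends to an annulus. It is not contained in a catenoid, because $p$ is not constant along the closed curvature line $x=0$.

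Finally, $P\geq1$ for $0\leq x\leq x_2$, since $\alpha,\beta\geq0$ there. As $\delta\to0$, we have $\Theta_2\leq\delta\ell\to0$ and
\[
c_2L_2=\int_0^\ell\omega_x(x_2,y)\,dy=2\pi\sqrt{1-\delta^2}+\delta^2\int_0^{x_2}\!\!\int_0^\ell P^{-2}\,dy\,dx\longrightarrow2\pi.
\]
After rescaling to the unit sphere and rotating, the arclength parametrisations of $X(\Gamma_2)$ therefore converge in $C^1$ to a great circle traversed once. Hence $\Gamma_2$ is simple for small $\delta$. By Theorem~\ref{thm:main}, the two spheres are distinct and $\Gamma_1$ is not simple.
\end{proof}

\end{document}
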